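\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1,textwidth=6truein]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Sharp energy bounds for the extended anyon gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ground-state energy of the homogeneous gas of extended anyons up to universal constants, for all values of the statistics parameter $\alpha$ and the flux radius, and we find its exact asymptotics in two limits. At high density the energy per particle and unit density tends to $\sqrt3|\alpha|$, which is below the average-field prediction $2\pi|\alpha|$. Near the bosonic point it is given by a Chern--Simons--Schr\"odinger variational problem and lies strictly above that prediction. For ideal anyons the limiting coefficient of $|\alpha|$ exceeds $4\pi$.
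\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Identical quantum particles in three dimensions are either bosons or fermions. In the plane, an exchange of two particles may multiply the wave function by an arbitrary phase $e^{i\pi\alpha}$, and one then speaks of anyons \cite{LM,GMS,Wi}. Anyons can be described as bosons which each carry a magnetic flux $2\pi\alpha$. For \emph{ideal} anyons this flux is concentrated at a point. For \emph{extended} anyons, which model quasiparticles of a host system, it is spread over a disk of radius $R$.

A homogeneous gas of density $\bar\varrho$ has two dimensionless parameters, $\alpha$ and the magnetic filling ratio $\gamma=R\bar\varrho^{1/2}$. We write its ground-state energy per particle as $e(\alpha,\gamma)\bar\varrho$. Replacing the fluxes by a constant field gives the average-field prediction $e=2\pi|\alpha|$, which has been expected to be accurate for large $\gamma$; see \cite[Section~6]{LL}.

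Building on work of Lundholm and Solovej \cite{LSo1,LSo2}, Larson and Lundholm \cite[Theorem~1.5]{LL} proved a lower bound for all parameters. It gives $e\ge c|\alpha|$ for $\gamma\ge2$, and
\begin{equation}\label{eq:LL}
e(\alpha,\gamma)\ge\frac{c|\alpha|}{K_\alpha+2|\alpha|\ln(2/\gamma)}\quad\text{for }0<\gamma<2,
\qquad K_\alpha=\sqrt{2|\alpha|}\,\frac{I_0(\sqrt{2|\alpha|})}{I_1(\sqrt{2|\alpha|})},
\end{equation}
where $c>0$ is universal and $I_0,I_1$ are modified Bessel functions. Their bound has a further term which survives as $\gamma\to0$, but only when $\alpha$ is a fraction with odd numerator. They also obtained $e\ge2\pi|\alpha|(1-o(1))$ as $\alpha\to0$ at fixed $\gamma>0$ \cite[Theorem~6.1]{LL}. Lundholm and Seiringer \cite{LSe} removed the arithmetic condition for ideal anyons. They showed that $e(\alpha,0)$ is comparable to
\[
\alpha_2:=\dist(\alpha,2\Z),
\]
and that $\liminf_{\alpha\to0}e(\alpha,0)/|\alpha|\ge\pi/4$; along $\alpha=1/k$ the constant $\pi$ is in \cite{LL}. Girardot and Rougerie \cite{GR} extended this method to prove a Lieb--Thirring inequality for extended anyons built on fermions.

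A second line of work concerns $N$ trapped anyons with $\alpha\sim1/N$. A nonlinear one-body functional was derived in \cite{LR}, and in \cite{Vi} for radii as small as $e^{-N^\eta}$, $\eta<1$. Its homogeneous limit was studied in \cite{CLR,CLR2}. For exponentially small or vanishing radii, Ataei, Lundholm and Girardot \cite{ALG} proved an upper bound with an additional quartic term. Lee and Triay \cite{LT} derived the corresponding dynamics for exponentially small radii, and record the matching lower bound for the energy as open.

Here we find the order of magnitude of $e(\alpha,\gamma)$ for all parameters, and its exact leading term in the dense and the almost-bosonic limits. In both limits $N\to\infty$ is taken first.

\subsection{The model}

For $R\ge0$ let $\ba_R(x):=x^\perp/\max\{|x|,R\}^2$, where $x^\perp$ is $x\in\R^2$ rotated by $\pi/2$. Its curl has total flux $2\pi$ and is uniform on the disk $B_R=B_R(0)$. The energy of a symmetric function $\Psi$ of $x_1,\dots,x_N\in\R^2$ is
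\[
T[\Psi]:=\sum_{j=1}^N\int|D_j\Psi|^2,\qquad
D_j:=-i\nabla_j+\alpha\sum_{k\ne j}\ba_R(x_j-x_k).
\]
With $Q_0$ a square of side $L$ we set, as in \cite{LL},
\begin{equation}\label{eq:e}
e(\alpha,\gamma):=\liminf_{N\to\infty,\ N/L^2=\bar\varrho}\ \frac1{\bar\varrho N}
\inf\bigl\{T[\Psi]:\Psi\in C_c^\infty(Q_0^N)\text{ symmetric},\ \|\Psi\|_2=1\bigr\}.
\end{equation}
Any symmetric finite-energy function with compact support in $Q_0^N$ may serve as a trial state. For $R=0$ this is because the minimal and maximal form domains agree \cite[Theorem~5]{LSo2}.

We use two basic inequalities. One is the pointwise diamagnetic inequality $|\nabla_j|\Psi||\le|D_j\Psi|$. The other is the short-range bound \cite[Lemma~1.1]{LL}
\begin{equation}\label{eq:SR}
T[\Psi]\ge W[\Psi]:=\frac{2|\alpha|}{R^2}\sum_{j\ne k}\int\1_{\{|x_j-x_k|<R\}}|\Psi|^2,
\end{equation}
where the sum is over ordered pairs and $W:=0$ if $R=0$.

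\subsection{Main bounds}

Let $\gamma_c:=(2/\sqrt3)^{1/2}\approx1.07$ be the filling ratio of a triangular lattice with spacing $R$.

\begin{theorem}[\textbf{Order of the energy}]\label{thm:order}\mbox{}\\
There is a universal constant $C$ such that $C^{-1}\Lambda\le e(\alpha,\gamma)\le C\Lambda$ for all $\alpha\in\R$ and $\gamma\ge0$, where
\[
\Lambda:=\begin{cases}
|\alpha|,&|\alpha|\le1,\\[2pt]
\alpha_2+1/\ln(2/\gamma),&|\alpha|>1,\ \gamma\le1,\\[2pt]
|\alpha|(1-\gamma_c/\gamma)_++\min\bigl\{|\alpha|^{2/3},(\gamma_c-\gamma)_+^{-2}\bigr\},&|\alpha|>1,\ \gamma>1,
\end{cases}
\]
with the conventions $1/0=\infty$ and $1/\infty=0$.
\end{theorem}

The case $\gamma=0$ is the theorem of \cite{LSe}. For $\gamma>0$ the order of the bound in \cite{LL} is improved in two places. First, the energy stays bounded away from zero as $\gamma\to0$ for every $\alpha\notin2\Z$. Second, for large $|\alpha|$ it grows like $|\alpha|^{2/3}$ at $\gamma_c$ and linearly above $\gamma_c$, whereas the bound of \cite[Theorem~1.5]{LL} stays bounded for each $\gamma<2$.

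\begin{theorem}[\textbf{The dense gas}]\label{thm:dense}\mbox{}\\
For $\gamma>0$ put $\nu:=\gamma^2/\gamma_c^2$, $k:=\lfloor\nu\rfloor$ and $\tau(\gamma):=\sqrt3\,k(2\nu-k-1)/\nu^2$. If $|\alpha|\gamma^2\ge1$, then
\[
|\alpha|\tau(\gamma)\le e(\alpha,\gamma)\le|\alpha|\tau(\gamma)+50\bigl(|\alpha|/\gamma\bigr)^{2/3}.
\]
In particular, for fixed $\alpha$ and for fixed $\gamma>0$ respectively,
\[
\lim_{\gamma\to\infty}e(\alpha,\gamma)=\sqrt3\,|\alpha|,\qquad
\lim_{|\alpha|\to\infty}\frac{e(\alpha,\gamma)}{|\alpha|}=\tau(\gamma).
\]
\end{theorem}

The average-field prediction therefore fails at high density. The upper bound comes from a triangular crystal of small clusters, in which each particle feels only the field of its own cluster.

For the last result let $\Omega:=(0,1)^2$ and $\bA[\varrho]:=\ba_0*\varrho$, with functions on $\Omega$ extended by zero. For $g\ge0$ define
\begin{equation}\label{eq:kappa}
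\cE_g[u]:=\int_\Omega\bigl|(-i\nabla+\bA[|u|^2])u\bigr|^2+g\int_\Omega|u|^4,
\qquad
\kappa(g):=\inf_{0\ne u\in C_c^\infty(\Omega)}\frac{\cE_g[u]}{\|u\|_2^4}.
\end{equation}

\begin{theorem}[\textbf{The almost-bosonic gas}]\label{thm:bosonic}\mbox{}\\
Consider a sequence of parameters $\alpha\ne0$, $\gamma\ge0$ such that $\alpha\to0$, $\alpha\gamma^2\to0$ and $|\alpha|\ln(1/\gamma)\to\omega\in[0,\infty]$. Then
\[
\frac{e(\alpha,\gamma)}{|\alpha|}\to\kappa(2\pi\tanh\omega).
\]
Moreover, $\kappa(g)>2\pi+g$ for all $g\ge0$. In particular,
\[
\lim_{\alpha\to0}\frac{e(\alpha,0)}{|\alpha|}=\kappa(2\pi)>4\pi,
\qquad
\lim_{\alpha\to0}\frac{e(\alpha,\gamma)}{|\alpha|}=\kappa(0)>2\pi\quad\text{for fixed }\gamma>0.
\]
\end{theorem}

These limits replace the lower bounds $\pi/4$, $\pi$ and $2\pi$ quoted above. The coupling $2\pi\tanh\omega$ was identified in \cite{ALG}; Proposition~\ref{prop:GP} below is the matching lower bound on a square. The question whether the homogeneous constant of $\cE_0$ exceeds $2\pi$ is raised in \cite{CLR2}. For ideal anyons, an equation of state of this form was predicted in \cite{Ko}, whose numerics suggest $\kappa(2\pi)\approx14.45$ in our units.

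All three theorems also hold with $\limsup$ in \eqref{eq:e}, by the same proofs. We do not prove that the limit in \eqref{eq:e} exists. In the crossover between the last two theorems, where $\alpha\to0$ and $|\alpha|\gamma^2\sim1$, we obtain only the order of the energy.

Section~\ref{sec:SR} combines \eqref{eq:SR} with disk packing, and Section~\ref{sec:LE} gives a local exclusion principle which is quadratic in the particle number. Section~\ref{sec:GP} contains the sharp local lower bound for small $\alpha$. Trial states are constructed in Section~\ref{sec:trial}, and the theorems are proved in Section~\ref{sec:gas}. Two properties of $\cE_g$ are left to the appendix.

Since $e(0,\gamma)=0$ and complex conjugation reverses the sign of $\alpha$, we assume from now on that $\alpha>0$. The letters $c,C$ denote positive constants, and $\langle\,\cdot\,\rangle$ is the expectation in the normalized state under consideration.

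\section{Short-range interaction}\label{sec:SR}

By a theorem of Blind \cite{Bl}, a packing of the plane by disks whose diameters have mutual ratios at least $4/5$ has density at most $\pi/\sqrt{12}$. (The theorem allows ratios down to about $0.743$.) Repeating a square periodically, we see that disjoint disks of this kind, with diameters $d_i$ and contained in a square of side $\ell$, satisfy
\begin{equation}\label{eq:pack}
\sum_id_i^2\le\frac2{\sqrt3}\,\ell^2.
\end{equation}

For $x>0$ let $p(x):=2k-k(k+1)/x$ with $k=\lfloor x\rfloor$. If $N$ particles are shared as evenly as possible among $M$ groups, there are $Np(N/M)$ ordered pairs within groups. The function $p$ is continuous, vanishes on $(0,1]$, and satisfies $0\le p'\le2$ and $x-1\le p(x)\le x$. Since $\tau(\gamma)=2p(\nu)/\gamma^2=\sqrt3\,p(\nu)/\nu$, we have
\begin{equation}\label{eq:tau}
\sqrt3\,(1-1/\nu)_+\le\tau(\gamma)\le\sqrt3\min\bigl\{1,2(1-1/\nu)_+\bigr\}.
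\end{equation}

The first lemma amounts to minimizing the classical energy of penetrable disks; compare S\"ut\H{o} \cite[Section~12]{Su}.

\begin{lemma}\label{lem:turan}
For all $\gamma>0$ we have $e(\alpha,\gamma)\ge\alpha\tau(\gamma)$.
\end{lemma}

\begin{proof}
Given a configuration in $Q_0$, join $j$ and $k$ by an edge if $|x_j-x_k|<R$. By \eqref{eq:pack}, an independent set has at most $M:=\lfloor\frac2{\sqrt3}(L+R)^2/R^2\rfloor$ vertices. Tur\'an's theorem \cite{Tu} states that such a graph has at least as many edges as a disjoint union of $M$ complete graphs, on $N$ vertices in total, whose sizes differ by at most one. Hence \eqref{eq:SR} gives $T[\Psi]\ge2\alpha R^{-2}Np(N/M)$. Finally, $N/M\to\nu$.
\end{proof}

Near close packing the zero-point motion must also be taken into account.

\begin{lemma}\label{lem:jam}
There is a universal $c>0$ such that for $\alpha\ge1$ and $1\le\gamma\le2$,
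\[
e(\alpha,\gamma)\ge c\min\bigl\{\alpha^{2/3},(\gamma_c-\gamma)_+^{-2}\bigr\}.
\]
\end{lemma}

\begin{proof}
Scale so that $R=1$, and put $\eps:=\max\{1/\nu-1,\alpha^{-1/3}/4\}\le1/4$. Let $N_t$ be the number of particles whose nearest neighbor is at distance less than $1+t$. By \eqref{eq:SR}, $2\alpha\langle N_0\rangle\le T[\Psi]$.

Fix all particles except $x_j$, and consider $f=|\Psi|$ as a function of $x_j$ along a ray from $x_k$ in the Voronoi cell of $x_k$. If the point at distance $r\in[1,1+\eps)$ lies in this convex cell, so do the points before it, and
\[
f(r)^2\le2f(r-\eps)^2+2\eps\int_{r-\eps}^r|f'|^2.
\]
Integrate in polar coordinates and over the other particles, and sum over $k$ and $j$. With the diamagnetic inequality this gives $\langle N_\eps\rangle\le C\langle N_0\rangle+C\eps^2T[\Psi]$.

Now center a disk of diameter $1+\eps$ at each particle not counted by $N_\eps$, and a disk of diameter $1$ at each particle counted by $N_\eps$ but not by $N_0$. These disks are disjoint, so \eqref{eq:pack} yields
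\[
(N-N_0)+2\eps(N-N_\eps)\le\tfrac2{\sqrt3}(L+2)^2=N\bigl(1/\nu+o(1)\bigr).
\]
As $1+2\eps-1/\nu\ge\eps$, it follows that
\[
(\eps-o(1))N\le\langle N_0\rangle+2\eps\langle N_\eps\rangle\le C(\alpha^{-1}+\eps^3)T[\Psi]\le C\eps^3T[\Psi].
\]
Since $\bar\varrho=\gamma^2\le4$, we obtain $e\ge c\eps^{-2}$. It remains to note that $1/\nu-1\le3(\gamma_c-\gamma)_+$.
\end{proof}

\section{Local exclusion}\label{sec:LE}

\subsection{Two elementary inequalities}

Let $K$ be a cube of side $s$ in any dimension, let $G\subseteq K$ be measurable, and let $f\in H^1(K)$. Then
\begin{equation}\label{eq:P}
(|G|/|K|)^{1/2}\|f\|_{L^2(K)}\le\|f\|_{L^2(G)}+s\|\nabla f\|_{L^2(K)}.
\end{equation}
Indeed, if $\bar f$ is the mean of $f$, the left side is at most $|G|^{1/2}|\bar f|+\|f-\bar f\|_2\le\|f\|_{L^2(G)}+2\|f-\bar f\|_2$, and $\|f-\bar f\|_2\le(s/\pi)\|\nabla f\|_2$.

The next lemma combines the Fourier argument of \cite{LW}, \cite[Lemma~3.1]{LL} with a boundary estimate in the manner of Dyson \cite{Dy}.

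\begin{lemma}\label{lem:radial}
Let $0\le a<\rho$, let $u$ be smooth on $\bar B_\rho$, and put
\[
q:=\int_{B_\rho}|(-i\nabla+\alpha\ba_a)u|^2,\qquad J:=\int_0^{2\pi}|u(\rho,\varphi)|^2\,d\varphi.
\]
\begin{enumerate}
\item[(i)] If $\alpha\le1/2$, then $q\ge\alpha\tanh(\alpha\ln(\rho/a))\,J$.
\item[(ii)] If $u$ is even, then $q+3\alpha_2a^{-2}\int_{B_a}|u|^2\ge\alpha_2J$.
\end{enumerate}
For $a=0$, the hyperbolic tangent is $1$ and the term with $B_a$ is absent.
\end{lemma}

\begin{proof}
Let $\theta=\alpha$ in (i) and $\theta=\alpha_2$ in (ii). We may assume that $\theta>0$ and $q<\infty$. On a circle of radius $r>a$, the $l$-th Fourier mode has angular energy $(l+\alpha)^2/r^2$. This is at least $\theta^2/r^2$, since in (ii) only even $l$ occur. For $f=|u|$ on a ray, expanding $\int(f'-hf)^2r\,dr\ge0$ gives
\[
\int_{r_0}^\rho\bigl(f'^2+Vf^2\bigr)r\,dr\ge\bigl[rhf^2\bigr]_{r_0}^\rho,\qquad V:=h^2+(rh)'/r.
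\]
Let $a>0$. For (i) take $r_0=a$ and $h=\theta r^{-1}\tanh(\theta\ln(r/a))$, so that $V=\theta^2/r^2$. For (ii) take $r_0=0$ and $h=\theta r/\max\{r,a\}^2$, so that $V=\theta^2/r^2$ for $r>a$ and $V\le3\theta/a^2$ for $r<a$. If $a=0$, then $q<\infty$ forces $u(0)=0$, and we take $h=\theta/r$ and $r_0\to0$. In each case, integration over the angle finishes the proof.
\end{proof}

\subsection{A quadratic exclusion bound}

Let $Q$ be an open square and $Y$ a finite family of points outside $Q$. For $\Phi$ smooth and symmetric on $\bar Q^n$, define
\[
T_{Q,Y}[\Phi]:=\sum_{j=1}^n\int_{Q^n}|D_j\Phi|^2\in[0,\infty],
\]
where $D_j$ now also contains the potential $\alpha\sum_{z\in Y}\ba_R(x_j-z)$. Let $W_Q[\Phi]$ be the expression in \eqref{eq:SR} for the $n$ particles, integrated over $Q^n$. For $Q$ of side $\ell$, let $E_n(\ell)$ be the infimum of $T_{Q,Y}[\Phi]+W_Q[\Phi]$ over all $Y$ and all normalized $\Phi$, with $E_0:=0$.

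If $Q$ is divided into squares $Q_i$ of side $\ell'$, and $n_i$ counts the particles in $Q_i$, then
\begin{equation}\label{eq:bracket}
T_{Q,Y}[\Phi]+W_Q[\Phi]\ge\Bigl\langle\sum_iE_{n_i}(\ell')\Bigr\rangle .
\end{equation}
To see this, split the integral according to which particles lie in which square, and drop from $W_Q$ the pairs in different squares. In the terms belonging to $Q_i$, freeze the particles outside $Q_i$ and add them to $Y$. The same argument applies to any nonnegative combination of the two forms.

The proof of the following bound adapts the subdivision method of \cite{LSe,GR}.

\begin{proposition}\label{prop:LE}
There is a universal $c_0>0$ such that $E_n(\ell)\ge c_0\alpha_2\,n(n-1)/\ell^2$ for all $\alpha$, all $n$ and all $\ell\ge R$.
\end{proposition}

\begin{proof}
For $n\ge2$ let $\sigma_n<\infty$ be the infimum of $\ell^2E_n(\ell)/(\alpha_2n^2)$ over $\alpha\notin2\Z$, $\ell>0$ and $0\le R\le\ell$. We must show that $\inf_n\sigma_n>0$.

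\emph{Step 1: $\sigma_n>0$ for each $n$.} Scale so that $\ell=1$. It suffices to find $G\subseteq Q^n$, with measure bounded below in terms of $n$ only, such that
\begin{equation}\label{eq:G}
T_{Q,Y}[\Phi]+W_Q[\Phi]\ge c\alpha_2\int_G|\Phi|^2.
\end{equation}
Indeed, one then applies \eqref{eq:P} to $|\Phi|$ on $Q^n$ and uses the diamagnetic inequality and $\alpha_2\le1$.

If $R\ge1/100$, take $G=\{|x_1-x_2|<1/100\}$ and use $W_Q$. Otherwise, center $Q$ at the origin and write $x_{1,2}=X\pm r$. Fix $|X|<1/20$ and $|x_k|>1/3$ for $k\ge3$. For $|r|\le1/5$ both $x_1$ and $x_2$ lie in $B_{1/4}$. There the potential of the other particles and of $Y$ is curl-free, and so equals $\nabla\chi$ for a smooth $\chi$. Thus
\[
D_1-D_2=-i\nabla_r+\alpha\ba_{R/2}(r)+\nabla_r\bigl(\chi(X+r)+\chi(X-r)\bigr).
\]
Apply Lemma~\ref{lem:radial}(ii) with $a=R/2$ to the even function $r\mapsto e^{i\chi(X+r)+i\chi(X-r)}\Phi$. Integrate over $\rho\in(1/10,1/5)$ and over the fixed variables. The first term is controlled by $T_{Q,Y}$, because $|(D_1-D_2)\Phi|^2\le2|D_1\Phi|^2+2|D_2\Phi|^2$. The second is controlled by $W_Q$, because $\alpha_2\le\alpha$. This gives \eqref{eq:G} with
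\[
G=\bigl\{|X|<1/20,\ 1/10<|r|<1/5,\ |x_k|>1/3\text{ for }k\ge3\bigr\}.
\]

\emph{Step 2: induction for $n\ge24$.} If $R\le\ell<2R$, divide $Q$ into nine equal squares. They have diameter less than $R$, so at least $n^2/9-n\ge n^2/18$ ordered pairs contribute to $W_Q$. Hence $\ell^2E_n(\ell)\ge\alpha_2n^2/9$.

If $\ell\ge2R$, then \eqref{eq:bracket} with four squares gives
\[
\ell^2E_n(\ell)\ge\alpha_2\min_{n_1+\dots+n_4=n}\ 4\sum_{i:\,n_i\ge2}\sigma_{n_i}n_i^2.
\]
We always have $4\sum_{n_i\ge2}n_i^2\ge n^2$. If all $n_i\ge2$, this is the Cauchy--Schwarz inequality. Otherwise at most three squares hold at least $n-3$ particles, and $\frac43(n-3)^2\ge n^2$. Treating separately the case in which some $n_i=n$, we find
\[
\sigma_n\ge\min\{1/9,\ 4\sigma_n,\ \sigma_2,\dots,\sigma_{n-1}\}.
\]
Since $0<\sigma_n<\infty$, the entry $4\sigma_n$ can be omitted. By induction, $\sigma_n\ge\min\{1/9,\sigma_2,\dots,\sigma_{23}\}$ for all $n\ge2$.
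\end{proof}

\section{Analysis of the almost-bosonic limit}\label{sec:GP}

Define the Neumann energy
\[
\cN_g(m):=\inf\bigl\{\cE_g[u]:u\in H^1(\Omega),\ \|u\|_2^2=m\bigr\}.
\]
The functional $\cE_g$ is finite and continuous on $H^1(\Omega)$, by the Hardy--Littlewood--Sobolev inequality
\begin{equation}\label{eq:HLS}
\|\bA[\varrho]\|_4\le C\|\varrho\|_{4/3}.
\end{equation}

\begin{proposition}\label{prop:GP}
Consider a sequence with $n\to\infty$, $\alpha n\to m\in(0,\infty)$, $R\to0$ and $\alpha\ln(1/R)\to\omega\in[0,\infty]$, where $R=0$ is allowed. Put $g=2\pi\tanh\omega$. Then for any $\eps\ge0$, any families $Y$ outside $\Omega$, and any normalized smooth symmetric $\Phi$ on $\bar\Omega^n$,
\[
\liminf\ \alpha\bigl((1+\eps)T_{\Omega,Y}[\Phi]+\eps W_\Omega[\Phi]\bigr)\ge\cN_{g+c_0\eps}(m).
\]
\end{proposition}

The proof occupies this section. We freeze all particles but one, and divide the energy of that particle between small disks around the others and the remaining region. The disks will give the quartic term, and the remaining region the magnetic term. This division is modeled on the one used for Bose gases by Lieb and Seiringer \cite{LiS}. As in \cite{LR}, the limit is identified by the quantum de Finetti theorem.

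\subsection{Compactness}

We pass to a subsequence realizing the lower limit, which we may assume to be finite. Constants may depend on the sequence, but not on $n$. For $y=(x_2,\dots,x_n)$ put
\[
\phi_y:=\Phi(\,\cdot\,,y),\qquad H(y)^2:=\int_\Omega\bigl(|D_1\phi_y|^2+|\phi_y|^2\bigr).
\]
By symmetry, $\int H^2\,dy=1+T_{\Omega,Y}[\Phi]/n\le C$. The diamagnetic and Sobolev inequalities give
\begin{equation}\label{eq:Sob}
\|\phi_y\|_{L^{12}(\Omega)}\le CH(y),\qquad\int_S|\phi_y|^2\le C|S|^{1/2}H(y)^2\quad\text{for }S\subseteq\Omega.
\end{equation}

Let $\Omega_\delta:=(\delta,1-\delta)^2$. On $\Omega_R$ the potential of $Y$ is smooth and curl-free, and so equals some $\nabla\chi$. Set $\chi=0$ elsewhere, and define
\[
\tilde\Phi:=\Phi\prod_{j=1}^ne^{i\chi(x_j)},\qquad\psi_y:=\tilde\Phi(\,\cdot\,,y),\qquad
A_y:=\alpha\sum_{k\ge2}\ba_R(\,\cdot-x_k).
\]
Then $\tilde\Phi$ is symmetric, $|\psi_y|=|\phi_y|$, and $|(-i\nabla+A_y)\psi_y|=|D_1\phi_y|$ on $\Omega_R$.

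Although $A_y$ need not be square integrable, we have $\|A_y\|_{L^{3/2}(\Omega)}\le C\alpha n\le C$ for \emph{every} $y$. Thus H\"older's inequality and \eqref{eq:Sob} give $\|A_y\psi_y\|_{4/3}\le CH(y)$. The embeddings $W^{1,4/3}\subset H^{1/2}\subset L^4$ hold on $\Omega_\delta$ uniformly in $\delta\le1/4$, so
\begin{equation}\label{eq:half}
\|\psi_y\|_{H^{1/2}(\Omega_\delta)}\le C\|\psi_y\|_{W^{1,4/3}(\Omega_\delta)}\le CH(y),\qquad R\le\delta\le1/4.
\end{equation}

Let $\Gamma^{(k)}$ be the $k$-particle density matrix of $\tilde\Phi$, with trace one, so that $\Gamma^{(1)}=\int|\psi_y\rangle\langle\psi_y|\,dy$. The form $\|\cdot\|_{H^{1/2}(\Omega_\delta)}^2$ defines an operator with compact resolvent on $L^2(\Omega_\delta)$. Let $\Pi$ be its spectral projection on $[0,\lambda]$, viewed as a finite-rank projection in $L^2(\Omega)$. By \eqref{eq:Sob} and \eqref{eq:half},
\[
\operatorname{Tr}\,(1-\Pi)\Gamma^{(1)}\le C(\delta^{1/2}+\lambda^{-1})
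\]
for large $n$. Hence a subsequence of $\Gamma^{(1)}$ converges in trace norm.

The quantum de Finetti theorem \cite[Section~2]{LNR} states that in this situation there is a Borel probability measure $P$ on the unit sphere of $L^2(\Omega)$ such that, along a further subsequence,
\begin{equation}\label{eq:dF}
\Gamma^{(k)}\to\int|v^{\otimes k}\rangle\langle v^{\otimes k}|\,dP(v)\quad\text{in trace norm, for every }k.
\end{equation}
By lower semicontinuity, \eqref{eq:half} implies $\int\|v\|_{H^{1/2}(\Omega_\delta)}^2dP\le C$ uniformly in $\delta$. Using the embedding into $L^4$ and letting $\delta\to0$, we obtain
\begin{equation}\label{eq:L4}
\int\|v\|_{L^4(\Omega)}^2\,dP(v)<\infty.
\end{equation}

From now on let $b:=n^{-2/3}$ and $S_y:=\Omega\cap\bigcup_{k\ge2}B_b(x_k)$. Note that $|S_y|\le\pi n^{-1/3}$.

\subsection{The energy away from the particles}

\begin{lemma}\label{lem:far}
For $P$-almost every $v$ we have $v\in H^1(\Omega)$, and
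\[
\liminf\int dy\int_{\Omega\setminus S_y}|D_1\phi_y|^2\ge\int\bigl\|(-i\nabla+m\bA[|v|^2])v\bigr\|_{L^2(\Omega)}^2\,dP(v).
\]
\end{lemma}

\begin{proof}
For $\xi\in C_c^\infty(\Omega;\mathbb C^2)$ and $n$ so large that $\xi$ is supported in $\Omega_R$, set
\[
F_\xi(y):=\int_{\Omega\setminus S_y}\bar\xi\cdot(-i\nabla+A_y)\psi_y.
\]
Fix $\eta>0$ and put $h_z(x):=-i\operatorname{div}\xi(x)+m\,\ba_\eta(x-z)\cdot\xi(x)$. This function is bounded uniformly in $x$ and $z$. In $F_\xi$ we restore the region $S_y$, integrate by parts, and replace $\alpha\ba_R$ by $m\ba_\eta/(n-1)$. Since $|S_y|\to0$ uniformly in $y$, and $\|\ba_R-\ba_\eta\|_{4/3}\le C\eta^{1/2}$ for $R\le\eta$, this gives
\begin{equation}\label{eq:Fxi}
\Bigl|F_\xi(y)-\frac1{n-1}\sum_{k\ge2}\langle h_{x_k},\psi_y\rangle\Bigr|\le C_\xi\bigl(\eta^{1/2}+o(1)\bigr)H(y).
\end{equation}

Let $B$ be the bounded operator on $L^2(\Omega^3)$ which, for fixed $x_2,x_3$, acts as $|h_{x_2}\rangle\langle h_{x_3}|$ in the first variable. By symmetry, the squared $L^2(dy)$-norm of the average in \eqref{eq:Fxi} is $\operatorname{Tr}B\Gamma^{(3)}+O(1/n)$. By \eqref{eq:dF} it converges to
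\[
\int\Bigl|\int_\Omega\langle h_z,v\rangle|v(z)|^2dz\Bigr|^2dP(v)
=\int\bigl|\bigl\langle\xi,(-i\nabla+m\,\ba_\eta*|v|^2)v\bigr\rangle\bigr|^2dP(v),
\]
where the gradient is distributional. Replacing $\ba_\eta$ by $\ba_0$ changes the last pairing by at most $C_\xi\eta^{1/2}\|v\|_4$. In view of \eqref{eq:L4} we may let $\eta\to0$ and conclude that
\begin{equation}\label{eq:Flim}
\lim\int|F_\xi|^2dy=\int|\langle\xi,Z_v\rangle|^2dP(v),\qquad Z_v:=(-i\nabla+m\bA[|v|^2])v.
\end{equation}

By the Gram--Schmidt procedure, choose an $L^2$-orthonormal sequence $\xi_i$ in $C_c^\infty(\Omega;\mathbb C^2)$ whose span is dense in that space for the $C^1$-norm. For fixed $J$ and large $n$, Bessel's inequality gives
\[
\int_{\Omega\setminus S_y}|D_1\phi_y|^2\ge\sum_{i\le J}|F_{\xi_i}(y)|^2.
\]
By \eqref{eq:Flim} and monotone convergence, the lower limit in the lemma is therefore at least $\int\sum_i|\langle\xi_i,Z_v\rangle|^2dP$. In particular the sum is finite for almost every $v$. When it is finite, $Z_v$ belongs to $L^2$ and the sum equals $\|Z_v\|_2^2$. Finally, $\bA[|v|^2]v\in L^2$ almost surely by \eqref{eq:HLS} and \eqref{eq:L4}, so $v\in H^1(\Omega)$.
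\end{proof}

\subsection{The energy near the particles}

For dyadic $\eta\le1$ let $\mathcal K_\eta$ be the partition of $\Omega$ into cells of side $\eta$, and let $n_K$ count the particles in the cell $K$. By \eqref{eq:dF},
\begin{equation}\label{eq:cells}
\lim_{n\to\infty}\frac1{n^2\eta^2}\sum_{K\in\mathcal K_\eta}\langle n_K^2\rangle
=\int\frac1{\eta^2}\sum_{K\in\mathcal K_\eta}\Bigl(\int_K|v|^2\Bigr)^2dP(v).
\end{equation}
As $\eta\to0$, the right side increases to $\int\|v\|_4^4\,dP$.

\begin{lemma}\label{lem:near}
If $\omega>0$, then
\[
\liminf\int dy\int_{S_y}|D_1\phi_y|^2\ge gm\int\|v\|_4^4\,dP(v).
\]
\end{lemma}

\begin{proof}
Here $R\le e^{-cn}$. Hence $R<b/2$ for large $n$, and
\[
g_n:=2\pi\tanh\bigl(\alpha\ln(b/(2R))\bigr)\to g.
\]
Choose a dyadic $s\in[n^{-1/3},2n^{-1/3})$. Call a point $x_k$ \emph{isolated} in a configuration if $B_{2b}(x_k)$ lies in one cell of $\mathcal K_s$ and contains no other point of that configuration.

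Fix $y$. The disks $B_b(x_k)$ around the points isolated in $y$ are disjoint. Each of them is disjoint from all other flux disks, including those of $Y$, so the corresponding potentials can be gauged away in it. Let $G_y$ be the union of the annuli $B_b(x_k)\setminus B_{b/2}(x_k)$ around these points, each of area $\beta:=3\pi b^2/4$. Integrating Lemma~\ref{lem:radial}(i) against $\rho\,d\rho$ over $(b/2,b)$ gives
\begin{equation}\label{eq:annuli}
\int_{S_y}|D_1\phi_y|^2\ge\frac{g_n\alpha}\beta\int_{G_y}|\phi_y|^2.
\end{equation}
If $K\in\mathcal K_s$ contains $p_K(y)$ points isolated in $y$, then $|G_y\cap K|=\beta p_K(y)$. Thus \eqref{eq:P} yields
\[
s^{-1}p_K(y)^{1/2}\|\phi_y\|_{L^2(K)}\le\beta^{-1/2}\bigl(\|\phi_y\|_{L^2(G_y\cap K)}+s\|D_1\phi_y\|_{L^2(K)}\bigr).
\]
Multiply by $\alpha^{1/2}$ and take the $L^2$-norm in $(K,y)$. Using \eqref{eq:annuli} and $\alpha^{1/2}s/b\le Cn^{-1/6}$, we find
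\begin{equation}\label{eq:near}
\Bigl(\frac\alpha{s^2}\int\sum_Kp_K(y)\|\phi_y\|_{L^2(K)}^2\,dy\Bigr)^{1/2}
\le\Bigl(\frac1{g_n}\int dy\int_{S_y}|D_1\phi_y|^2\Bigr)^{1/2}+Cn^{-1/6}.
\end{equation}

Let $n_K'$ count the points in $K$ which are isolated in the full configuration $(x_1,y)$, and let $n'$ be their total number. If $x_1$ is such a point in $K$, then $p_K(y)\ge n_K'-1$. By symmetry, the square of the left side of \eqref{eq:near} is therefore at least
\[
\frac\alpha{ns^2}\sum_{K\in\mathcal K_s}\langle n_K'(n_K'-1)\rangle
\ge\frac\alpha{n\eta^2}\Bigl(\sum_{K\in\mathcal K_\eta}\langle n_K^2\rangle-2n\langle n-n'\rangle\Bigr)-\frac\alpha{s^2}
\]
for any dyadic $\eta\ge s$. Here we used the Cauchy--Schwarz inequality within each larger cell, and then $n_K^2-n_K'^2\le2n(n_K-n_K')$.

We have $\alpha/s^2\to0$. Moreover, for given $y$, the point $x_1$ fails to be isolated only on a set of area at most $4\pi nb^2+8b/s\le Cn^{-1/3}$. Hence $\langle n-n'\rangle\le Cn^{5/6}$ by \eqref{eq:Sob}. The lemma now follows from \eqref{eq:cells}, on letting first $n\to\infty$ and then $\eta\to0$.
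\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:GP}]
For fixed $\eta$ and large $n$ we have $R\le\eta$ and $\alpha_2=\alpha$. Thus \eqref{eq:bracket}, Proposition~\ref{prop:LE} and \eqref{eq:cells} give
\[
\liminf\frac1n\bigl(T_{\Omega,Y}[\Phi]+W_\Omega[\Phi]\bigr)\ge c_0m\int\|v\|_4^4\,dP(v).
\]
Add $\eps$ times this inequality to those of Lemma~\ref{lem:far} and, if $\omega>0$, Lemma~\ref{lem:near}. Since $\alpha n\to m$, the lower limit in the proposition is at least
\[
\int\cE_{g+c_0\eps}[\sqrt m\,v]\,dP(v)\ge\cN_{g+c_0\eps}(m).\qedhere
\]
\end{proof}

\section{Trial states}\label{sec:trial}

Groups of particles at distance at least $R$ from one another decouple, exactly as for ideal anyons in \cite[Lemma~3.1]{LSe}.

\begin{lemma}[Gluing]\label{lem:glue}
Let $K_i$ be finitely many disjoint compact convex sets at mutual distances at least $R$. Let $\Phi_i$ be normalized symmetric $n_i$-particle states supported in $K_i^{n_i}$. Then there is a normalized symmetric state $\Psi$ of $\sum_in_i$ particles in $\bigcup_iK_i$ with $T[\Psi]=\sum_iT[\Phi_i]$.
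\end{lemma}

\begin{proof}
For $i<l$, the convex set $K_i-K_l$ avoids $B_R\cup\{0\}$. On it, $\ba_R$ is therefore the gradient of a smooth branch of $\arg$. Multiply $\bigotimes_i\Phi_i$ by $e^{-i\alpha\arg(x_j-x_k)}$ for all pairs $x_j\in K_i$, $x_k\in K_l$ with $i<l$. This cancels the potentials between different groups. Now symmetrize. Different assignments of labels to the sets $K_i$ have disjoint supports, so the normalized energy is unchanged.
\end{proof}

\begin{lemma}[Clusters]\label{lem:cluster}
Let $R>0$, and suppose that $d\le R$ or $n=1$. Then a square of diameter $d$ supports a normalized symmetric $n$-particle state with
\[
T[\Phi]\le\frac{2\alpha\,n(n-1)}{R^2}+\frac{4\pi^2n}{d^2}.
\]
\end{lemma}

\begin{proof}
Let $\phi$ be the Dirichlet ground state of the square. It is a product of cosines, hence log-concave, and its eigenvalue is $4\pi^2/d^2$. Put
\[
S:=\frac\alpha{2R^2}\sum_{j<k}|x_j-x_k|^2,\qquad F:=\prod_j\phi(x_j),\qquad\Phi:=e^{-S}F.
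\]
On the support of $\Phi$ we have $D_j=-i\nabla_j+(\nabla_jS)^\perp$. As $\Phi$ is real, $T[\Phi]=\int\Phi\,(-\Delta+|\nabla S|^2)\Phi$. Furthermore,
\[
(-\Delta+|\nabla S|^2)\Phi=\bigl(\Delta S+4\pi^2n/d^2+2\nabla S\cdot\nabla\ln F\bigr)\Phi.
\]
Here $\Delta S=2\alpha n(n-1)/R^2$, and log-concavity gives
\[
\nabla S\cdot\nabla\ln F=\frac\alpha{R^2}\sum_{j<k}(x_j-x_k)\cdot\bigl(\nabla\ln\phi(x_j)-\nabla\ln\phi(x_k)\bigr)\le0.\qedhere
\]
\end{proof}

For weak coupling we use the Jastrow states of \cite{ALG}. We include the estimate because we need it uniformly in the parameters.

\begin{lemma}[Jastrow states]\label{lem:jastrow}
For each normalized $v\in C_c^\infty(\Omega)$ there is $n_0=n_0(v)\ge5$ with the following property. Let $n\ge n_0$, $b=n^{-2}$, $R\ge0$ and $|\theta|\le M/n$. Let $f\in H^1_{\mathrm{loc}}(\R^2)$ be radial, with $0\le f\le1$, $f=1$ outside $B_b$, and
\[
I:=\int_{B_b}\bigl(|\nabla f|^2+\theta^2|\ba_R|^2f^2\bigr)\le M/n.
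\]
Then, for the statistics parameter $\theta$, the state $\Phi=\prod_{j<k}f(x_j-x_k)\prod_jv(x_j)$ satisfies
\[
\frac{T[\Phi]}{n\|\Phi\|_2^2}\le\bigl\|(-i\nabla+\theta n\,\ba_R*|v|^2)v\bigr\|_2^2+nI\|v\|_4^4+C_{v,M}\frac{\ln n}n.
\]
\end{lemma}

\begin{proof}
A union bound gives $\|\Phi\|_2^2\ge1-\pi n^2b^2\|v\|_\infty^2=1-C_vn^{-2}$. We choose $n_0$ so that this is at least $1/2$. Put $\ba^>:=\ba_R\1_{B_b^c}$ and
\[
w:=\1_{B_b}|{-i}\nabla f+\theta\ba_Rf|,\qquad G:=\Bigl(-i\nabla_1+\theta\sum_{k\ge2}\ba^>(x_1-x_k)\Bigr)v(x_1).
\]
Then $\int w^2=I$ and $\int w\le b\sqrt{\pi I}\le Cn^{-5/2}$. Since $f\le1$,
\[
|D_1\Phi|\le\Bigl(|G|+|v(x_1)|\sum_{k\ge2}w(x_1-x_k)\Bigr)\prod_{k\ge2}|v(x_k)|.
\]

Fix $x_1\in\Omega$, and let $\mathbb E$ be the expectation for independent $x_2,\dots,x_n$ with density $|v|^2$. The potential in $G$ has mean $\theta n\,(\ba_R*|v|^2)(x_1)+O(1/n)$ and variance at most $C\theta^2n\ln n$. Hence
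\[
\mathbb E|G|^2\le\bigl|(-i\nabla+\theta n\,\ba_R*|v|^2)v(x_1)\bigr|^2+Cn^{-1}\ln n.
\]
Separating equal and unequal indices gives
\[
\mathbb E\Bigl(\sum_kw(x_1-x_k)\Bigr)^2\le nI\bigl(|v(x_1)|^2+Cb\bigr)+Cn^{-3}.
\]
Where $w(x_1-x_k)\ne0$, the $k$-th term in $G$ vanishes. The rest of $G$ is independent of $x_k$, and its modulus has bounded expectation. Thus $\sum_k\mathbb E\bigl[|G|\,w(x_1-x_k)\bigr]\le Cn\int w\le Cn^{-3/2}$. Integration over $x_1$ completes the proof.
\end{proof}

We need two choices of $f$. For the first, let $\theta=\alpha$. If $0<R<b$, take
\[
f(x)=\frac{\cosh(\alpha\ln_+(|x|/R))}{\cosh(\alpha\ln(b/R))}\quad\text{on }B_b.
\]
Take $f=(|x|/b)^\alpha$ on $B_b$ if $R=0$, and $f=1$ if $R\ge b$. For $R<|x|<b$ we have $\Delta f=\alpha^2f/|x|^2$, so this annulus contributes $2\pi bf'(b)$ to $I$. The core contributes at most $\pi\alpha^2/2$. Hence
\begin{equation}\label{eq:soft}
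I\le2\pi\alpha\tanh\bigl(\alpha\ln_+(b/R)\bigr)+\pi\alpha^2/2.
\end{equation}

For the second, let $0<R<b$ and write $\alpha=2q+\theta$ with $q\in\Z$ and $|\theta|=\alpha_2$. Take
\[
f(x)=\frac{\sinh(\alpha_2\ln_+(|x|/R))}{\sinh(\alpha_2\ln(b/R))}\quad\text{on }B_b,
\]
understood as a limit if $\alpha_2=0$. In the same way,
\begin{equation}\label{eq:hard}
I=2\pi\alpha_2\coth\bigl(\alpha_2\ln(b/R)\bigr)\le2\pi\bigl(\alpha_2+1/\ln(b/R)\bigr).
\end{equation}
Now $\Phi$ vanishes whenever two particles are within distance $R$. Consequently, the symmetric state $\Phi\prod_{j<k}e^{-2iq\arg(x_j-x_k)}$ has the same energy for the parameter $\alpha$ as $\Phi$ has for $\theta$.

\section{Application to the homogeneous gas}\label{sec:gas}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
The lower bound is Lemma~\ref{lem:turan}. For the upper bound let $0<\eps\le1$. Center squares of diameter $\eps R$ at the points of a triangular lattice with spacing $(1+\eps)R$. Their mutual distances are at least $R$, and the number $M$ of squares inside $Q_0$ satisfies $N/M\to(1+\eps)^2\nu$. Share the particles among them as evenly as possible. Lemmas~\ref{lem:glue} and~\ref{lem:cluster}, together with $p'\le2$, give
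\[
e(\alpha,\gamma)\le\frac{2\alpha}{\gamma^2}\,p\bigl((1+\eps)^2\nu\bigr)+\frac{4\pi^2}{\eps^2\gamma^2}
\le\alpha\tau(\gamma)+6\sqrt3\,\alpha\eps+\frac{4\pi^2}{\eps^2\gamma^2}.
\]
Take $\eps=(\alpha\gamma^2)^{-1/3}$ and note that $6\sqrt3+4\pi^2<50$. The two limits follow, since $\tau(\gamma)\to\sqrt3$ as $\gamma\to\infty$ by \eqref{eq:tau}.
\end{proof}

If $0<\gamma<\gamma_c$, we may instead use any lattice spacing $a$ with $R<a<\gamma_c\bar\varrho^{-1/2}$, squares of diameter $a-R$, and at most one particle per square. Letting $a$ increase to its upper limit gives
\begin{equation}\label{eq:single}
e(\alpha,\gamma)\le4\pi^2(\gamma_c-\gamma)^{-2}.
\end{equation}

Below we glue copies of a fixed $n$-particle state. If $n$ does not divide $N$, the remaining particles are placed in one further square, at a cost which stays bounded as $N\to\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:order}]
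\emph{Lower bounds.} By \eqref{eq:SR} and Proposition~\ref{prop:LE}, applied to $Q_0$ itself, $2T[\Psi]\ge c_0\alpha_2N(N-1)/L^2$. Thus
\[
e(\alpha,\gamma)\ge c_0\alpha_2/2\quad\text{for all }\gamma\ge0,
\]
which settles the case $\alpha\le1$.

Let $\alpha>1$. The recurrence and the power series for Bessel functions give $xI_0(x)/I_1(x)=2+xI_2(x)/I_1(x)\le2+x^2/4$, so $K_\alpha\le2+\alpha/2$. Hence \eqref{eq:LL} supplies the remaining term $c/\ln(2/\gamma)$ for $\gamma\le1$. For $1<\gamma\le2$ use Lemma~\ref{lem:turan}, \eqref{eq:tau} and Lemma~\ref{lem:jam}. For $\gamma>2$, Lemma~\ref{lem:turan} and \eqref{eq:tau} give $e\ge c\alpha$, while $\Lambda\le2\alpha$.

\emph{Upper bounds.} For $\alpha>1$ and $\gamma>1$, combine Theorem~\ref{thm:dense} with \eqref{eq:tau} and \eqref{eq:single}. If $\alpha\le1$ and $\alpha\gamma^2\ge1$, then Theorem~\ref{thm:dense} gives $e\le52\alpha$.

For the other cases fix $v$, and hence $n_0$, in Lemma~\ref{lem:jastrow}. Given $n\ge n_0$, scale so that $\bar\varrho=n/5$, that is, $R=\gamma\sqrt{5/n}$. Place Jastrow states in unit squares arranged with period $2$; for large $L$ there are more squares than needed. If $R\le1$ and the hypotheses of Lemma~\ref{lem:jastrow} hold with a universal $M$, then Lemma~\ref{lem:glue} gives $e\le C/n$.

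If $\alpha\le1$ and $\alpha\gamma^2<1$, take $n=\lceil n_0/\alpha\rceil$. Then $R\le1$ and $\alpha n\le n_0+1$, and \eqref{eq:soft} gives $I\le8\alpha$. Hence $e\le C\alpha$. By periodicity in $\alpha$, this also covers $\gamma=0$ for every $\alpha$.

If $\alpha>1$ and $0<\gamma\le\gamma_0$, take $n=\lceil2n_0/\Lambda\rceil$. For a small enough universal $\gamma_0$ we have $\Lambda\le2$, so that $n_0\le n\le2n_0\ln(2/\gamma)+1$ and $R\le\gamma$. Decreasing $\gamma_0$ if necessary,
\[
\ln(b/R)\ge\ln(1/\gamma)-2\ln n\ge\tfrac12\ln(2/\gamma).
\]
Then \eqref{eq:hard} gives $I\le4\pi\Lambda$. Also $|\theta|\le\Lambda$ and $n\Lambda\le2n_0+2$, so $e\le C\Lambda$. Finally, for $\alpha>1$ and $\gamma_0<\gamma\le1$ we have $\Lambda\ge c$, and \eqref{eq:single} suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bosonic}]
Put $g=2\pi\tanh\omega$. The inequality $\kappa(g)>2\pi+g$ is Proposition~\ref{prop:strict}.

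\emph{Upper bound.} Fix $m>0$ and a normalized $v\in C_c^\infty(\Omega)$. Let $n=\lceil m/\alpha\rceil$, and scale so that $\bar\varrho=n-1$. Then $R=\gamma/\sqrt{n-1}\to0$ and $\alpha\ln_+(n^{-2}/R)\to\omega$. For the first choice of $f$, \eqref{eq:soft} gives $\limsup nI\le gm$. Also, $\ba_R*|v|^2\to\bA[|v|^2]$ uniformly.

Place copies of the Jastrow state in the unit squares of a grid in $Q_0$. Since $v$ has compact support and $R\to0$, Lemma~\ref{lem:glue} applies. With Lemma~\ref{lem:jastrow} it yields
\[
\limsup\frac{e(\alpha,\gamma)}\alpha\le\frac1m\Bigl(\bigl\|(-i\nabla+m\bA[|v|^2])v\bigr\|_2^2+gm\|v\|_4^4\Bigr)=\frac{\cE_g[\sqrt m\,v]}{m^2}.
\]
The infimum over $m$ and $v$ is $\kappa(g)$.

\emph{Lower bound.} Fix $\eps>0$ and $0<\kappa'<\kappa(g)$. Since $\kappa$ is nondecreasing, Proposition~\ref{prop:ND} provides $m_0>0$ such that
\[
\cN_{g+c_0\eps}(m)>\kappa'm^2\quad\text{for all }m\ge m_0/2.
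\]
Scale so that $\bar\varrho=m_0/\alpha$. Then $R=\gamma\sqrt{\alpha/m_0}\to0$ and $\alpha\ln(1/R)\to\omega$. Let $F_n$ be the infimum of $(1+\eps)T_{\Omega,Y}+\eps W_\Omega$ over all $Y$ and all normalized $n$-particle states, with $F_0=0$. We claim that, far enough along the sequence,
\begin{equation}\label{eq:tangent}
\alpha F_n\ge\kappa'(2m_0\alpha n-m_0^2)\quad\text{for all }n\ge0.
\end{equation}

Otherwise, choose a violating $n$ along a subsequence. Then $\alpha n>m_0/2$, because $F_n\ge0$. Moreover $\alpha n$ is bounded, because $\alpha F_n\ge c_0\eps\alpha^2n(n-1)$ by Proposition~\ref{prop:LE}. We may thus assume that $\alpha n\to m\ge m_0/2$. Proposition~\ref{prop:GP} then gives
\[
\liminf\alpha F_n>\kappa'm^2\ge\kappa'(2m_0m-m_0^2),
\]
which is a contradiction.

Now fix parameters for which \eqref{eq:tangent} holds, and cover $Q_0$ by $\lceil L\rceil^2$ unit squares. By \eqref{eq:SR} and the argument for \eqref{eq:bracket}, every normalized $\Psi$ satisfies
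\[
(1+2\eps)\alpha T[\Psi]\ge\alpha\bigl((1+\eps)T[\Psi]+\eps W[\Psi]\bigr)\ge\kappa'\bigl(2m_0\alpha N-m_0^2\lceil L\rceil^2\bigr).
\]
Since $L^2=\alpha N/m_0$, letting $N\to\infty$ gives $(1+2\eps)e(\alpha,\gamma)\ge\kappa'\alpha$. As $\eps$ and $\kappa'$ were arbitrary, the proof is complete.
\end{proof}

\appendix
\section{Two properties of the effective functional}

The comparison of boundary conditions follows the approach of \cite[Lemma~3.8]{CLR}, where $g=0$.

\begin{proposition}\label{prop:ND}
For $g>0$ we have $\liminf_{m\to\infty}\cN_g(m)/m^2\ge\kappa(g)$.
\end{proposition}

\begin{proof}
It suffices to consider $u\in H^1(\Omega)$ with $\|u\|_2^2=m$ and $\cE_g[u]\le\kappa(g)m^2$. Then $\|u\|_4^4\le Cm^2$. Fix $\delta\in(0,1/4)$ and put $d=m^{-3/4}$. Among the $\lfloor\delta/d\rfloor$ disjoint frames $\Omega_{id}\setminus\Omega_{(i+1)d}$ contained in $\Omega\setminus\Omega_\delta$ there is one, $F=\Omega_a\setminus\Omega_{a+d}$, with $\int_F|u|^4\le C_\delta m^2d$.

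Let $0\le\zeta\le1$ be Lipschitz, with $\zeta=1$ on $\Omega_{a+d}$, $\zeta=0$ outside $\Omega_a$, and $|\nabla\zeta|\le1/d$. Write
\[
|u|^2=|\zeta u|^2+\sigma+|u|^2\1_{\Omega\setminus\Omega_a},\qquad\sigma:=(1-\zeta^2)|u|^2\1_F.
\]
On $\Omega_a$, the potential generated by the last term is a smooth gradient $\nabla\chi\in L^4$. The function $\tilde u:=e^{i\chi}\zeta u$ lies in $H_0^1(\Omega)$, and
\[
(-i\nabla+\bA[|\tilde u|^2])\tilde u=e^{i\chi}\bigl(\zeta(-i\nabla+\bA[|u|^2])u-iu\nabla\zeta-\bA[\sigma]\zeta u\bigr).
\]
Since $|F|\le4d$, H\"older's inequality and \eqref{eq:HLS} give
\begin{align*}
\|u\nabla\zeta\|_2&\le d^{-1}|F|^{1/4}\|u\|_{L^4(F)}\le C_\delta m^{7/8},\\
\|\bA[\sigma]u\|_2&\le C|F|^{1/4}\|u\|_{L^4(F)}^2\|u\|_4\le C_\delta m^{15/16}.
\end{align*}
Hence $\cE_g[\tilde u]\le\cE_g[u]+o(m^2)$. Also,
\[
\|\tilde u\|_2^2\ge m-(4\delta)^{1/2}\|u\|_4^2\ge(1-C\sqrt\delta)m.
\]
By continuity, the inequality $\cE_g[\tilde u]\ge\kappa(g)\|\tilde u\|_2^4$ holds on $H_0^1(\Omega)$. Let $m\to\infty$ and then $\delta\to0$.
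\end{proof}

\begin{proposition}\label{prop:strict}
For all $g\ge0$ we have $\kappa(g)>2\pi+g$.
\end{proposition}

\begin{proof}
Since $\|u\|_4\ge\|u\|_2$ on $\Omega$, we have $\kappa(g)\ge\kappa(0)+g$. It thus suffices to treat $g=0$. Let $u\in C_c^\infty(\Omega)$, $m=\|u\|_2^2$ and $\Pi=-i\nabla+\bA[|u|^2]$. Then $[\Pi_1,\Pi_2]=-2\pi i|u|^2$, and therefore
\begin{equation}\label{eq:Bog}
\cE_0[u]-2\pi m^2=\int_\Omega\Bigl(|(\Pi_1-i\Pi_2)u|^2+2\pi(|u|^2-m)^2\Bigr).
\end{equation}
In particular $\kappa(0)\ge2\pi$.

Suppose that $\cE_0[u]/m^2\to2\pi$ along some sequence. The diamagnetic inequality gives $\cE_0[u]\ge2\pi^2m$, so eventually $m\ge1$. Put $k=\lceil\sqrt m\rceil$ and $\mu=m/k^2\in[1/4,1]$; we may assume that $\mu\to\mu_0$. Divide $\Omega$ into $k^2$ cells $z+\Omega/k$, and on each of them consider $x\mapsto k^{-1}u(z+x/k)$. The potential generated by the other cells is curl-free there, and we gauge it away. This produces functions $w\in H^1(\Omega)$ with the momenta $\Pi^w=-i\nabla+\bA[|w|^2]$.

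Averaged over the cells, $\|\Pi^ww\|_2^2$ equals $k^{-4}\cE_0[u]\le C$. Likewise, the average of
\[
\|(\Pi_1^w-i\Pi_2^w)w\|_2^2+2\pi\bigl\||w|^2-\mu\bigr\|_2^2
\]
is $k^{-4}$ times \eqref{eq:Bog}, which tends to zero. Choose a cell on which both quantities are at most three times their averages. The corresponding functions $w$ are bounded in $L^4$, and hence in $H^1(\Omega)$ by \eqref{eq:HLS}. A subsequence converges weakly in $H^1$ and strongly in $L^4$ to some $w_0$, which satisfies
\[
|w_0|^2=\mu_0,\qquad(\Pi_1^0-i\Pi_2^0)w_0=0,\qquad\Pi^0:=-i\nabla+\bA[\mu_0\1_\Omega].
\]
As $|w_0|$ is constant, both $\bar w_0\Pi_1^0w_0$ and $\bar w_0\Pi_2^0w_0$ are real. The equation therefore forces $\Pi_1^0w_0=\Pi_2^0w_0=0$. The potential is smooth in $\Omega$, so in the sense of distributions
\[
0=[\Pi_1^0,\Pi_2^0]w_0=-2\pi i\mu_0w_0.
\]
This contradicts $|w_0|^2=\mu_0\ge1/4$.
\end{proof}

\end{document}
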